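\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Localized Equivariant L-Classes]
{Localized Equivariant L-Classes for Topological Actions on Singular Spaces}
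\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55N33, 57N80, 57R20, 57S10, 57S17}
\keywords{Witt spaces, self-dual sheaves, characteristic classes,
topological transformation groups, $G$-signature}

\begin{abstract}
For a simplicial action of a finite group on a triangulated Witt
pseudomanifold, Banagl expressed the L-class of the orbit space as an
average of equivariant L-classes. We prove such a formula for arbitrary
continuous actions on topological Witt pseudomanifolds, with no condition
on the fixed point sets. Our classes lie in the \v{C}ech homology of these
sets and depend only on the topological germ of the action along them.
Their degrees are the equivariant signatures, which gives a $G$-signature
theorem for all orientation preserving periodic homeomorphisms. The orbit
space need not be stratifiable, but it belongs to a sheaf theoretic class
of Witt spaces that is closed under finite quotients. Among compact groups,
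the orbit space theorem holds precisely for the totally disconnected ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a finite group $G$ act on a compact oriented Witt pseudomanifold $X$,
preserving the orientation, and let $\pi:X\to X/G$ be the quotient map.
Suppose for the moment that $X$ is triangulated and the action simplicial.
Banagl \cite[Cor.~7.3, Thm.~10.1]{ban} proved that $X/G$ is then a Witt
pseudomanifold, attached to each $g\in G$ a class
$L_*(g,X)\in H_*(X;\C)^G$, and showed that the Goresky-MacPherson-Siegel
class \cite{gm1}, \cite{siegel} of the quotient is
\[ L_*(X/G)=\frac1{|G|}\sum_{g\in G}\pi_*L_*(g,X). \]
For rational homology manifolds this is due to Zagier \cite{zagier}. Both
authors build their classes from equivariant signatures of transverse
point preimages, so the triangulation enters the very definition.

In this paper, $X$ need not be triangulable and the action is only assumed
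to be continuous. Such actions can be wild even on spheres. For instance,
let $C$ be a compact contractible smooth $4$-manifold whose boundary is not
simply connected. A rotation of $D^4$ of prime order that fixes only the
origin acts on $\partial(C\times D^4)\approx S^7$ with fixed set
$\partial C$. An infinite equivariant connected sum, compactified by a
point, is an action on $S^7$ whose fixed set is not locally simply
connected. This set is the non-manifold locus of the orbit space, which is
therefore not a stratified pseudomanifold.

We thus work with \emph{generalized Witt spaces}
(Definition \ref{def.witt}). These are the spaces that carry a self-dual
sheaf complex satisfying the support conditions of the lower middle
perversity. Such a complex is unique, and no stratification is involved.
Oriented topological Witt pseudomanifolds and oriented rational cohomology
manifolds are examples. Our first result is a $G$-signature theorem for
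these spaces.

\begin{thm*}
Let $X$ be a compact oriented generalized Witt space and $g$ an orientation
preserving homeomorphism of $X$ of finite order. There is a class
\[ \cL_*(g,X)\in \check H_*(X^g;\C) \]
in the \v{C}ech homology of the fixed point set with the following
properties.
\begin{enumerate}
\item It depends only on the oriented topological germ of $(X,g)$ along
$X^g$.
\item Its degree is the equivariant signature $\Sign(g,X)$.
\item If $X$ and $g$ are smooth near $X^g$, then it is Poincar\'e dual to
the Atiyah-Singer class.
\item If $g$ belongs to a finite group $G$ acting simplicially on a
triangulated Witt pseudomanifold, preserving the orientation, then the
$G$-average of its image in $H_*(X;\C)$ is Banagl's class $L_*(g,X)$.
\end{enumerate}
\end{thm*}

(See Theorem \ref{thm.local} and Propositions \ref{prop.simplicial},
\ref{prop.smooth}.) We put $L_*(X)=\cL_*(1,X)$. By (4), this is the usual
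$L$-class whenever $X$ is a triangulated Witt pseudomanifold. The main
result is Theorem \ref{thm.main}:

\begin{thm*}
Let a finite group $G$ act by orientation preserving homeomorphisms on a
compact oriented generalized Witt space $X$. Then $X/G$ is an oriented
generalized Witt space, and
\begin{equation}\label{equ.main}
L_*(X/G)=\frac1{|G|}\sum_{g\in G}\pi^g_*\,\cL_*(g,X),
\end{equation}
where $\pi^g:X^g\to X/G$ is the restriction of $\pi$. If $X/G$ is a
topological pseudomanifold, then it satisfies the Witt condition.
\end{thm*}

The localized classes and the averaging formula are in fact obtained for
every equivariant self-dual complex satisfying a weak local finiteness
condition. This covers twisted coefficients, and equivariant self-dual
sheaves on pseudomanifolds that are not Witt. We also determine how far the
group may be enlarged (Theorem \ref{thm.range}). For actions on
pseudomanifolds, the second theorem holds for all totally disconnected
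compact groups, with a Haar integral in place of the average. For every
other compact group, the orbit space of an action on a closed manifold can
fail to be Witt.

Let us describe the method. Novikov \cite{novikov} expressed the signature
of a hypersurface through a cup product form on the ambient space, and this
form makes sense without transversality. Gromov \cite{gromov} reduced
higher codimension to codimension one, using products of surfaces that
carry flat indefinite Hermitian bundles. We apply these two ideas to
invariant functions. The new ingredient is a second family of surfaces,
symmetric under a rotation and carrying flat unitary bundles whose traces
at the two poles differ. They allow us to impose the equation $z=0$, for
any continuous function with $z\circ g=\lambda z$ and $\lambda\neq1$,
without changing the equivariant signature (Proposition
\ref{prop.deletion}). These equations cut out $X^g$. No induction over
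orbit types is needed, so the topology of the fixed sets plays no role.

The closest earlier results are the following. Banagl, Leichtnam and Piazza
\cite{blp} constructed the equivariant K-homology class of the signature
operator on a Thom-Mather Witt space, and computed $\Sign(g,X)$ when the
fixed set is normally nonsingular. Aligholi \cite[Thm.~4.2]{ali1} related
the localized Chern character of that class to $L_*(g,X)$. He thereby
obtained a formula of the shape (\ref{equ.main}) for simplicial actions on
even dimensional triangulated Witt pseudomanifolds; see also \cite{ali2}.
Lipschitz actions on manifolds were treated by Rothenberg, Rosenberg and
Weinberger \cite{rothw}, \cite{rosw}. Cappell, Shaneson and Weinberger
\cite{csw} announced an equivariant $KO[\frac12]$-class and a
$G$-signature theorem for topological actions on Witt spaces, under
regularity assumptions on the fixed sets. We remove such assumptions, but
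do not recover torsion information. Ranicki and Weiss \cite{rw} gave a
nonequivariant sheaf theoretic construction of $L$-classes, with a
finiteness condition similar to ours.

The passage to profinite groups uses the Hilbert-Smith theorem, proved by
Pardon \cite{pardon} in dimension three and by OpenAI \cite{openai} in all
dimensions. The latter proof also rests on self-dual sheaves and on Haar
averaging in a chart. We claim no novelty for that theorem, but include a
short derivation from our localization principle.

Two questions are left open. For an element $g$ of infinite order in a
compact Lie group, we show that $\Sign(g,X)$ is determined by the germ of
the action along $X^g$ (Corollary \ref{cor.lie}), but we do not construct a
canonical class on $X^g$. Furthermore, we do not compare $\cL_*(g,X)$ with
Aligholi's analytic class in the homology of $X^g$ itself.

\section{Duality Complexes}\label{sec.duality}

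We collect the sheaf theory that will be needed; see \cite[Ch.~V]{borel}
and \cite[Ch.~II, III]{ks} for background. Dimension means cohomological
dimension over $\R$: we write $\dim Z\le d$ if $H^i_c(Z;\mathcal F)=0$ for
all $i>d$ and all sheaves $\mathcal F$ of real vector spaces. Spaces that
carry sheaves are locally compact, separable, metrizable and finite
dimensional. For compact $F$, the \v{C}ech homology $\check H_k(F;\C)$ is
the dual of the sheaf cohomology $H^k(F;\C)$. The \emph{degree} of a class
is its value on $1\in H^0(F;\C)$. Let $\omega_W$ be the dualizing complex
of $W$. When an integer $n$ is given, we put
$\cD=R\mathcal{H}om(-,\omega_W[-n])$.

\begin{defn}
A \emph{duality complex} of dimension $n$ on $W$ is an object $\cS$ of the
bounded derived category of sheaves of complex vector spaces, together with
a graded Hermitian pairing $\cS\otimes\bar\cS\to\omega_W[-n]$, such that
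\begin{enumerate}
\item[(D1)] the adjoint $\cS\to\cD\bar\cS$ is an isomorphism, and
\item[(D2)] each open neighborhood $U$ of a point contains an open
neighborhood $U'$ for which $H^*(U;\cS)\to H^*(U';\cS)$ has finite rank.
\end{enumerate}
Real duality complexes are defined with symmetric pairings, and are
complexified when necessary.
\end{defn}

The pairing yields a functional $\int$ on $H^n_c(W;\cS\otimes\bar\cS)$. By
(D1) and Verdier duality, an element $y\in H^{n-i}_c(W;\cS)$ is zero if
$\int y\cup\bar b=0$ for all $b\in H^i(W;\cS)$. The next lemma is standard
(compare \cite[II.17]{bredon}).

\begin{lemma}\label{lem.finite}
If $K$ is a compact subset of an open set $U$, then
$H^i(U;\cS)\to H^i(K;\cS)$ has finite rank.
\end{lemma}
\begin{proof}
We use induction on $i$, the case $i\ll0$ being trivial. Call a compact set
$K\subset U$ good if $H^i(U)\to H^i(K')$ has finite rank for some compact
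neighborhood $K'\subset U$ of $K$. By (D2), every point has a good
neighborhood. It thus suffices to show that the union of two good sets
$K_1,K_2$ is good. Choose compact neighborhoods $K_j''$ of $K_j$ in the
interior of $K'_j$. A subspace of finite codimension in $H^i(U)$ restricts
to zero on both $K'_j$. By the Mayer-Vietoris sequence, its image in
$H^i(K_1'\cup K_2')$ comes from $H^{i-1}(K_1'\cap K_2')$. This group has
finite dimensional image in $H^{i-1}(K_1''\cap K_2'')$ by induction. Hence
$H^i(U)\to H^i(K_1''\cup K_2'')$ has finite rank.
\end{proof}

By a \emph{flat bundle} we mean a complex local system of finite rank with
a nondegenerate, possibly indefinite, Hermitian form. Duality complexes can
be restricted to open sets and tensored with flat bundles, since both
axioms are local. If $M$ is an oriented manifold and $p:M\times W\to W$ the
projection, then $p^*\cS$ is a duality complex of dimension $n+\dim M$,
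because $p^!=p^*[\dim M]$. Products always carry this complex.

A \emph{lift} of a homeomorphism $g$ of $W$ is an isomorphism
$g_*\cS\cong\cS$ in the derived category that preserves the pairing. It
makes $g$ act on the cohomology of invariant subsets. For constant
coefficients this action is $(g^{-1})^*$. We call $\cS$
\emph{$G$-equivariant} if lifts of all $g\in G$ are given and are
compatible with composition.

Let $H$ be a complex vector space with a Hermitian form of finite rank and
an isometric automorphism $g$. Let $P$ be the quotient of $H$ by the
radical, and $P_\lambda$ the generalized eigenspaces of $g$. Then
$P_\lambda\perp P_\mu$ unless $\lambda\bar\mu=1$. We set
\[ \Sign(g,H)=\sum_{|\lambda|=1}\lambda\,\sign(P_\lambda). \]
If $I\subset P$ is invariant and isotropic, then the corresponding property
of the ordinary signature, applied to each $P_\lambda$, gives
\begin{equation}\label{equ.witt}
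\Sign(g,P)=\Sign(g,I^\perp/I).
\end{equation}
If a finite group $G$ acts on $P$ isometrically, then $P=P_+\oplus P_-$
with invariant definite summands, and
$\Sign(g,P)=\tr(g|P_+)-\tr(g|P_-)$. Therefore
\begin{equation}\label{equ.character}
\sign(P^G)=\frac1{|G|}\sum_{g\in G}\Sign(g,P).
\end{equation}

For compact $X$ and $n=2m$, we define $\Sign(g,X;\cS)$ by the Hermitian
form $i^{m^2}\int a\cup\bar b$ on $H^m(X;\cS)$. For odd $n$, it is zero by
definition. When $\cS$ is the intersection complex of a Witt
pseudomanifold, this is the number $\Sign(g,X)$ of \cite[\S8]{ban}. Indeed,
for odd $m$ the form is positive on the $i$-eigenspace of the complex
structure $J$ used there, and negative on its conjugate.

\section{Generalized Witt Spaces and Their Orbit Spaces}\label{sec.witt}

We show here that the Witt property passes to all finite quotients, once it
is stated without reference to strata. Fix $n$. A bounded real complex
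$\cA$ is \emph{of type $e$} if $\cH^i(\cA)=0$ for $i<0$ and if, for each
$i>0$, the sheaf $\cH^i(\cA)$ vanishes outside a closed set of dimension at
most $n-2i-e$. On an $n$-dimensional topological pseudomanifold, the
intersection complexes $IC_{\bar m}$ and $IC_{\bar n}$ for the lower and
upper middle perversities, indexed to begin in degree $0$, are of type $2$
and $1$, respectively. Type $2$ implies type $1$.

\begin{defn}\label{def.witt}
An \emph{oriented generalized Witt space} of dimension $n$ is a space $X$
with an $n$-dimensional real duality complex $\cS_X$ of type $2$ and an
isomorphism $\cS_X|_{X-Z}\cong\R_{X-Z}$, where $Z$ is closed and nowhere
dense and $\dim Z\le n-2$. The \emph{orientation} is the map
$\R_{X-Z}\to\omega_{X-Z}[-n]$ given by the pairing. Orientations are
identified if they agree outside a closed set of dimension at most $n-2$.
\end{defn}

An oriented topological Witt pseudomanifold is an example, with
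$\cS_X=IC_{\bar m}$, by \cite{gm2}. An oriented rational cohomology
manifold is an example with $\cS_X=\R_X$. The following lemma is a version
of the uniqueness theorem of \cite{gm2} that does not assume
constructibility.

\begin{lemma}\label{lem.rigid}
Let $\cA$ be of type $2$ and $\cB$ of type $1$. If $Z\subset X$ is closed,
$\dim Z\le n-2$ and $U=X-Z$, then the restriction map
$\Hom(\cA,\cD\cB)\to\Hom(\cA|_U,\cD\cB|_U)$ is bijective.
\end{lemma}
\begin{proof}
The map is dual to $H^n_c(U;\cA\otimes\cB)\to H^n_c(X;\cA\otimes\cB)$. So
it is enough that $H^q_c(Z;\cA\otimes\cB)=0$ for $q\ge n-1$. This follows
from the hypercohomology spectral sequence, because
$(\cH^i(\cA)\otimes\cH^j(\cB))|_Z$ is supported on a closed set of
dimension at most $n-2-i-j$. To see this, use the bound on $Z$ if $i=j=0$,
the bound $n-2i-2$ if $i\ge\max(j,1)$, and the bound $n-2j-1$ if $j>i$.
\end{proof}

Apply the lemma to two complexes as in Definition \ref{def.witt}. Since
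they are self-dual, the identity of $\R_{X-Z}$ extends uniquely to an
isomorphism between them, and it is an isometry if the orientations agree.
Thus $\cS_X$ is determined by the oriented space. Every orientation
preserving homeomorphism has a canonical lift, and these lifts are
compatible with composition. Multiplying the orientation by a positive
locally constant function yields an isometric complex, since the square
root of the function extends to an automorphism of $\cS_X$. We write
$\Sign(g,X)=\Sign(g,X;\cS_X)$.

\begin{prop}\label{prop.pseudo}
If a generalized Witt space $X$ is a topological pseudomanifold, then it is
orientable, satisfies the Witt condition, and $\cS_X\cong IC_{\bar m}$.
\end{prop}
\begin{proof}
The top stratum $M$ meets $X-Z$, so it has dimension $n$, and $M-Z$ is
oriented. For every ball $B\subset M$ we have
$H^n_c(B-Z;\R)\cong H^n_c(B;\R)$, so $B-Z$ is connected. Hence the
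orientation extends over $M$, and $\cD$ interchanges $IC_{\bar m}$ and
$IC_{\bar n}$ by \cite{gm2}. Apply Lemma \ref{lem.rigid} with
$\cA\in\{\cS_X,IC_{\bar m}\}$ and $\cB\in\{\cS_X,IC_{\bar n}\}$. It shows
that the identity on $M-Z$ extends to mutually inverse maps between $\cS_X$
and $IC_{\bar m}$. Dualizing, we get
$IC_{\bar m}\cong\cS_X\cong IC_{\bar n}$, which is the Witt condition.
\end{proof}

Now let a finite group $G$ act on $X$, with quotient map $\pi:X\to Y$, and
let $\cS$ be a $G$-equivariant duality complex. The functor $\pi_*$ is
exact. The idempotent $\frac1{|G|}\sum_g g$ of $\pi_*\cS$ splits in the
bounded derived category \cite{bs}. We denote its image by $(\pi_*\cS)^G$.

\begin{thm}\label{thm.orbit}
The complex $(\pi_*\cS)^G$ is a duality complex on $Y$. If $X$ is an
oriented generalized Witt space and $G$ preserves the orientation, then $Y$
is an oriented generalized Witt space with $\cS_Y=(\pi_*\cS_X)^G$.
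\end{thm}
\begin{proof}
Let $Z\subset X$ be closed and invariant. Every sheaf $\mathcal F$ of real
vector spaces on $\pi(Z)$ is a direct summand of $\pi_*\pi^*\mathcal F$.
Hence $\dim\pi(Z)\le\dim Z$. In particular, $Y$ is finite dimensional.

As $\pi$ is proper, the trace $\pi_*\omega_X\to\omega_Y$ gives $\pi_*\cS$ a
pairing that satisfies (D1). Axiom (D2) follows from Lemma
\ref{lem.finite}. The pairing is $G$-invariant, so the idempotent is
self-adjoint. Its image is thus an orthogonal summand and inherits both
axioms.

In the Witt case, replace $Z$ and the sets that support the sheaves
$\cH^i(\cS_X)$ by the unions of their translates. This preserves the
dimension bounds, and the images in $Y$ obey the same bounds. The
cohomology sheaves of $(\pi_*\cS_X)^G$ are $(\pi_*\cH^i(\cS_X))^G$, so this
complex is of type $2$. Outside the nowhere dense set $\pi(Z)$, it equals
$(\pi_*\R)^G=\R$.
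\end{proof}

The orientation of $Y$ is the pushforward of that of $X$. For a simplicial
action it differs from the usual orientation of $X/G$ by a positive locally
constant factor, which is immaterial, as noted above.

\section{Equivariant Signatures in Codimension One}\label{sec.codimone}

In Sections \ref{sec.codimone}--\ref{sec.classes}, we fix a profinite group
$\Gamma$ that is topologically generated by one element $g$. Finite cyclic
groups suffice for everything except Section \ref{sec.compact}. Spaces
carry continuous $\Gamma$-actions, and duality complexes and flat bundles
carry lifts of $g$. Every compact invariant set has arbitrarily small
relatively compact invariant open neighborhoods.

Let $\C_\lambda$ denote a continuous one-dimensional representation of
$\Gamma$ on which $g$ acts by $\lambda$. The number $\lambda$ is a root of
unity. The letter $V$ stands for an ordered product
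$\C_{\lambda_1}\times\dots\times\C_{\lambda_r}$, $r\ge0$. The group acts
trivially on $\R$ and on $\C=\C_1$.

A \emph{cycle over $V$} is a triple $(W,\cS,\phi)$, where $\cS$ is an odd
dimensional duality complex on $W$ and
\[ \phi=(t,z_1,\dots,z_r):W\longrightarrow\R\times V \]
is an equivariant map with compact zero set. We shall assign to each cycle
a complex number $\nu(W,\cS,\phi)$, invariant under isomorphisms, with the
following properties.
\begin{enumerate}
\item[(N1)] If $U_1,\dots,U_k$, $k\ge0$, are disjoint invariant open sets
covering $\phi^{-1}(0)$, then $\nu(W,\cS,\phi)=\sum_j\nu(U_j,\cS,\phi)$.
\item[(N2)] Let $\cW\subset W\times[0,1]$ be open and invariant, $E$ a flat
bundle on $\cW$, and $\Phi:\cW\to\R\times V$ an equivariant map with
compact zero set. Then the value
$\nu(\cW_\tau,\cS\otimes E_\tau,\Phi_\tau)$ on the slice at $\tau$ does not
depend on $\tau$.
\item[(N3)] Let $M$ be a closed oriented manifold of even dimension with
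trivial action, and $E$ a flat bundle on $M$ on which $g$ acts with finite
order. Then
\[ \nu(M\times W,E\boxtimes\cS,\phi\circ\mathrm{pr}_W)
   =\Sign(g,M;E)\,\nu(W,\cS,\phi). \]
\end{enumerate}

This section treats the case $V=0$. Let $\cS$ have dimension $2m+1$, and
put $Z=t^{-1}(0)$ and $W_\pm=\{\pm t\ge0\}$. For any complex $\mathcal F$,
the closed cover $W=W_-\cup W_+$ has a Mayer-Vietoris sequence
\[ H^q_c(W_-;\mathcal F)\oplus H^q_c(W_+;\mathcal F)\longrightarrow
   H^q(Z;\mathcal F)\stackrel{\delta}{\longrightarrow}
   H^{q+1}_c(W;\mathcal F). \]
The sign of $\delta$ is chosen so that $u_t=\delta(1)\in H^1_c(W;\R)$ is
the positive generator when $t=\id_\R$. We define a Hermitian form on
$H^m(Z;\cS)$ by
\[ h(a,b)=i^{m^2}\int\delta(a\cup\bar b). \]
It does not change if $W$ is replaced by a neighborhood of $Z$. If $b$ is
defined on all of $W$, then $\delta(a\cup\bar b)=\delta a\cup\bar b$.
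Consequently, the pullback of $h$ to $H^m(W;\cS)$ is Novikov's form
$i^{m^2}\int u_t\cup a\cup\bar b$. It has finite rank by Lemma
\ref{lem.finite}. Let $P(W)$ be its nondegenerate quotient, and set
\[ \nu(W,\cS,t)=\Sign(g,P(W)). \]
For compact $X$ with an even dimensional duality complex, the definition
gives
\begin{equation}\label{equ.cylinder}
\nu(\R\times X,\cS,\mathrm{pr}_\R)=\Sign(g,X;\cS).
\end{equation}

The class $u_t$ depends only on the sign of $t$ outside a compact set
$K\supset Z$. Indeed, up to a universal sign it is the image of the
characteristic function of $\{t>0\}$ under
$H^0(W-K)\to H^1_K(W)\to H^1_c(W)$. To check this, shrink $W$ so that $t$
maps it properly to an open interval, and pull back from the interval.

\begin{prop}\label{prop.codimone}
Properties (N1), (N2) and (N3) hold for $V=0$.
\end{prop}
\begin{proof}
(N1) Additivity for disjoint unions is clear. We must show that $\nu$ does
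not change on passing to an invariant open neighborhood $W'$ of $Z$. Using
$W'\subset W'\cup\{t<0\}\subset W$ and symmetry, we may assume that
$W_-\subset W'$. Let $A\subset P(W')$ be the image of $H^m(W;\cS)$, and let
$a\in H^m(W';\cS)$ be orthogonal to $A$. Then
$\int\delta(a|_Z)\cup\bar b=0$ for all $b\in H^m(W;\cS)$. By duality,
$\delta(a|_Z)=0$ in $H^{m+1}_c(W;\cS)$. Thus $a|_Z=y_-+y_+$, where $y_\pm$
is restricted from $H^m_c(W_\pm;\cS)$.

The products $y_+\cup\bar y_+$, $y_-\cup\bar y_-$ and $a\cup\bar y_-$ all
extend to compactly supported classes on $W_+$ or on $W_-$. They are
therefore annihilated by $\delta$, and
\[ h(a,a)=h(a-y_-,a-y_-)=h(y_+,y_+)=0. \]
So $A^\perp$ is isotropic, and $A^\perp\subset A^{\perp\perp}=A$. It
follows that $P(W)\cong A/A^\perp$ equivariantly, and (\ref{equ.witt})
applies.

(N2) Fix $\tau_0$. By compactness, there are an invariant open set $U$, a
compact set $K\subset U$ and an interval neighborhood $J$ of $\tau_0$ such
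that $U\times J\subset\cW$ and all zeros of $\Phi_\tau$, $\tau\in J$, lie
in $K$. By (N1) we may work on $U$. Parallel transport along $J$ identifies
the bundles $E_\tau|_U$ equivariantly. The sign of $\Phi_\tau$ on $U-K$ is
independent of $\tau\in J$, and hence so is $u_{\Phi_\tau}$. Thus the form
does not change, and $\nu$ is locally constant in $\tau$.

(N3) Let $\dim M=2k$. By the K\"unneth formula, the relevant group is
$\bigoplus_jH^j(M;E)\otimes H^{m+k-j}(W;\cS)$. The sums over $j<k$ and over
$j>k$ are invariant, isotropic, and orthogonal to the term $j=k$. They
contribute nothing, by (\ref{equ.witt}). The term $j=k$ carries the tensor
product of the two forms, since $i^{(m+k)^2}=(-1)^{mk}i^{m^2}i^{k^2}$. Now
decompose $H^k(M;E)$ into orthogonal eigenlines of $g$.
\end{proof}

\section{Test Surfaces and Higher Codimension}\label{sec.surfaces}

The coordinates $z_j$ will be eliminated one at a time. For each root of
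unity $\lambda$, we fix once and for all a closed connected invariant
surface $\Sigma_\lambda\subset\R\times\C_\lambda$, a flat bundle
$E_\lambda$ on it, and a number $\kappa_\lambda\ne0$. Each surface is
oriented as the boundary of the compact region that it encloses.

For $\lambda=1$ we follow Gromov \cite{gromov}. Let $\Sigma_1$ have genus
$2$, and let $E_1$ come from a lift to $SL_2(\R)\cong SU(1,1)$ of a
Fuchsian representation. The group $\Gamma$ acts trivially. By the twisted
signature formula of Atiyah and Meyer \cite{atiyah}, \cite{meyer}, the
signature of $H^1(\Sigma_1;E_1)$ is $\pm4$. We call this number $\kappa_1$.

\begin{lemma}\label{lem.surface}
For $\lambda\ne1$, one can choose $\Sigma_\lambda$ to meet the axis
$\R\times0$ transversely in exactly two points $p_-<p_+$, and $E_\lambda$
to be unitary, in such a way that
\[ \kappa_\lambda:=\tr(g|E_{\lambda,p_+})-\tr(g|E_{\lambda,p_-})
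   =2-\lambda-\bar\lambda\ne0. \]
\end{lemma}
\begin{proof}
Let $d$ be the order of $\lambda$. Take a smooth torus
$S\subset\R\times\C$ that meets the axis in two points $p_\pm$ and is
parallel to $\C$ near them. Let $\Sigma_\lambda$ be its preimage under
$(t,z)\mapsto(t,z^d)$. The fundamental group of $S-\{p_\pm\}$ is
\[ \langle a,b,\gamma_+,\gamma_-\mid[a,b]=\gamma_+\gamma_-\rangle, \]
where $\gamma_\pm$ encircles $p_\pm$. With $\xi=e^{\pi i/d}$, the
assignment
\[ a\mapsto\begin{pmatrix}\xi&0\\0&\bar\xi\end{pmatrix},\quad
   b\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
   \gamma_+\mapsto1,\quad
   \gamma_-\mapsto\begin{pmatrix}\xi^2&0\\0&\bar\xi^2\end{pmatrix} \]
defines a flat $SU(2)$-bundle. Its pullback to $\Sigma_\lambda-\{p_\pm\}$
is equivariant for the deck group and has trivial local monodromy. It
therefore extends equivariantly over $p_\pm$. On the fiber at $p_\pm$,
rotation by $2\pi/d$ acts as the image of $\gamma_\pm$ or its inverse.
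Hence $g$ has trace $2$ at $p_+$ and trace $\lambda+\bar\lambda$ at $p_-$.
\end{proof}

Fix an invariant tubular neighborhood
$T_\lambda\cong(-1,1)\times\Sigma_\lambda$, contained in a ball of radius
$C_\lambda$ about the origin. Let $\rho:T_\lambda\to(-1,1)$ be the
projection, increasing outward, and extend $E_\lambda$ over $T_\lambda$.
For $\lambda\neq1$, the tube meets the axis in two intervals
$I_\pm\ni p_\pm$. On $I_\pm$, the function $\rho$ has the sign of
$\pm(t-p_\pm)$.

Let $(W,\cS,\phi)$ be a cycle with $r\ge1$, and write $\lambda=\lambda_1$.
Choose a relatively compact invariant open neighborhood $U$ of
$\phi^{-1}(0)$. Choose $R>0$ so large that $|\phi|>C_\lambda/R$ on the
frontier $\partial U$. With $\psi=(Rt,Rz_1)$, the \emph{reduction} of the
cycle is
\[ W'=U\cap\psi^{-1}(T_\lambda),\qquad \cS'=\cS\otimes\psi^*E_\lambda,
   \qquad \phi'=(\rho\circ\psi,z_2,\dots,z_r). \]
The zero set of $\phi'$ consists of the points of $U$ where
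$\psi\in\Sigma_\lambda$ and $z_2=\dots=z_r=0$. These equations imply
$|\phi|\le C_\lambda/R$, so they have no solution on $\partial U$. The zero
set is thus compact, and the reduction is a cycle. We define inductively
\[ \nu(W,\cS,\phi)=\kappa_\lambda^{-1}\,\nu(W',\cS',\phi'). \]

\begin{prop}
The number $\nu$ is well defined and satisfies (N1), (N2), (N3) for every
$V$.
\end{prop}
\begin{proof}
Assume this for $r-1$. As $R$ increases through a compact interval, the
reductions form a family as in (N2), so $R$ is irrelevant. If
$U_0\subset U$ is a smaller neighborhood, take $R$ so large that
$|\phi|>C_\lambda/R$ on $\overline U-U_0$. The two reductions then have the
same zero set, and (N1) shows that $U$ is irrelevant.

For (N1), take $U$ to be a disjoint union of subsets of the $U_j$. For
(N2), compactness shows that a single pair $(U,R)$ serves all parameters
near a given $\tau_0$. The reductions again form a family as in (N2). For
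(N3), use $M\times U$ and note that reduction commutes with the product.
\end{proof}

\begin{lemma}\label{lem.sign}
$\nu(W,\cS,(-t,z))=-\nu(W,\cS,(t,z))$.
\end{lemma}
\begin{proof}
Restrict to $U$ as above and choose $\epsilon>0$ with $|\phi|>\epsilon$ on
$\partial U$. The homotopy $(t^2-\tau,z)$, $|\tau|\le\epsilon^2$, has
compact zero set, and has no zeros for $\tau<0$. So $\nu$ vanishes on
$(t^2-\epsilon^2,z)$. On $\{\pm t>0\}$, the functions $t^2-\epsilon^2$ and
$\pm t-\epsilon$ have the same sign. By (N1) and (N2), the values of $\nu$
on $(t-\epsilon,z)$ and $(-t-\epsilon,z)$ add up to zero. Finally, deform
$\epsilon$ to $0$.
\end{proof}

The next statement is the source of all localization results in this paper.

\begin{prop}\label{prop.deletion}
Suppose that $\lambda_j\ne1$, and that the map obtained from $\phi$ by
omitting $z_j$ still has compact zero set. Then omitting $z_j$ does not
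change $\nu$.
\end{prop}
\begin{proof}
The homotopy that replaces $z_j$ by $\tau z_j$, $0\le\tau\le1$, has compact
zero set. We may therefore assume that $z_j\equiv0$. If $j>1$, reduce both
cycles with the same $(U,R)$ and use induction on $j$.

Let $j=1$ and $z'=(z_2,\dots,z_r)$. Then $W'$ is the disjoint union of the
two sets $U\cap\{Rt\in I_\pm\}$. On these, $\psi^*E_\lambda$ is constant
with fiber $E_{\lambda,p_\pm}$, and $\rho\circ\psi$ has the sign of
$\pm(Rt-p_\pm)$. By (N1), (N2), and (N3) with $M$ a point,
\[ \nu(W',\cS',\phi')=\sum_\pm\tr(g|E_{\lambda,p_\pm})\;
   \nu\big(U,\cS,(\pm(Rt-p_\pm),z')\big). \]
Deform $p_\pm$ to $0$. During the deformation all zeros satisfy
$|\phi|\le C_\lambda/R$, so they stay away from $\partial U$. By Lemma
\ref{lem.sign}, the sum equals $\kappa_\lambda\,\nu(W,\cS,(t,z'))$.
\end{proof}

Now let $\cS$ be an \emph{even} dimensional duality complex on $W$, and let
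$z:W\to V$ be equivariant with compact zero set. We put
\[ \sigma(g;W,z)=\nu(\R\times W,\cS,\id_\R\times z). \]
This number inherits (N1), (N2) and Proposition \ref{prop.deletion}. For
compact $W$ and $V=0$, it is $\Sign(g,W;\cS)$ by (\ref{equ.cylinder}).

\begin{lemma}\label{lem.transverse}
Let $D\subset\C^r$ be an open ball about $0$, with trivial action, and let
$W_0$ carry an even dimensional duality complex. Let
$s:D\times W_0\to V$ be equivariant, and suppose that $s_0=s(0,-)$ has
compact zero set. Then
\[ \sigma(g;D\times W_0,(\mathrm{pr}_D,s))=\sigma(g;W_0,s_0). \]
\end{lemma}
\begin{proof}
The homotopy $(v,w)\mapsto(v,s(\tau v,w))$ has a constant zero set. So we
may assume that $s(v,w)=s_0(w)$. By (N1) we may replace $D$ by $\C^r$, and
by induction we may take $r=1$. For large $R$, the reduction of
$\R\times\C\times W_0$ is $R^{-1}T_1\times U_0$, where $U_0$ is a
neighborhood of $s_0^{-1}(0)$. As a cycle, it is the product of
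$(\Sigma_1,E_1)$ with $((-1,1)\times U_0,\cS,\id\times s_0)$. By (N3), the
first factor contributes $\kappa_1$, which cancels the normalization.
\end{proof}

\begin{lemma}\label{lem.eigen}
For every compact set $K\subset W-W^g$, there is an equivariant map
$s:W\to V$, with $V^g=0$, that has no zero on $K$.
\end{lemma}
\begin{proof}
Let $x\in K$. The group $\Gamma/\Gamma_x$ has a nontrivial character
$\chi$, and $\chi(g)\ne1$ because $g$ is a topological generator. Extend
the function $\gamma x\mapsto\chi(\gamma)$ from the orbit to a continuous
function $e$ on $W$. Then
$z(y)=\int_\Gamma\overline{\chi(\gamma)}\,e(\gamma y)\,d\gamma$ is an
equivariant map to $\C_{\chi(g)}$ with $z(x)=1$. By compactness, finitely
many such maps suffice.
\end{proof}

\begin{cor}\label{cor.vanish}
If $g$ fixes no zero of $z$, then $\sigma(g;W,z)=0$.
\end{cor}
\begin{proof}
Choose $s$ as in Lemma \ref{lem.eigen} for $K=z^{-1}(0)$. Then
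$\sigma(g;W,z)=\sigma(g;W,(z,s))$ by Proposition \ref{prop.deletion}, and
$(z,s)$ has no zeros.
\end{proof}

\section{Localized Equivariant $L$-Classes}\label{sec.classes}

Let $X$ be a compact $\Gamma$-space with a duality complex $\cS$ of
dimension $n$, and put $F=X^g$. We define a functional on $H^k(F;\C)$ for
each $k$. It is zero if $k\not\equiv n\pmod 2$. For $k\equiv n$ we use the
stable cohomotopy group
\[ \pi^k_s(F)=\varinjlim_N\,[S^N\wedge F_+,S^{k+N}]. \]
The Hurewicz map $\pi^k_s(F)\otimes\Q\to H^k(F;\Q)$ is an isomorphism. This
is Serre's theorem \cite{serre} for finite polyhedra. It extends to compact
metrizable $F$, because both sides turn inverse limits of finite polyhedra
into direct limits.

Write $S^N=\R^N\cup\{\infty\}$ and take $N\ge1$ with $k+N=2r$. Represent an
element of $\pi^k_s(F)$ by a map
\[ f:S^N\times F\longrightarrow S^{2r}=\C^r\cup\{\infty\},
   \qquad f(\{\infty\}\times F)=\infty. \]
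The set $F$ is closed in the metrizable space $X/\Gamma$, and $S^{2r}$ is
an absolute neighborhood retract. Hence $f$ has an invariant extension
$\tilde f:S^N\times O\to S^{2r}$ with
$\tilde f(\{\infty\}\times O)=\infty$, for some invariant open neighborhood
$O$ of $F$. Choose an equivariant map $s:O\to V$ with $V^g=0$ and with
compact zero set. One exists by Lemma \ref{lem.eigen}, applied to $K=X-O$.
The open set $W=\tilde f^{-1}(\C^r)\subset\R^N\times O$ carries a duality
complex of even dimension $n+N$. The zero set of
$(\tilde f,s):W\to\C^r\times V$ is closed in $S^N\times s^{-1}(0)$ and thus
compact. We set
\[ \ell(f)=\sigma(g;W,(\tilde f,s)). \]

\begin{lemma}\label{lem.ell}
The number $\ell(f)$ is independent of $O$, $s$ and $\tilde f$, and $\ell$
defines a homomorphism $\pi^k_s(F)\to\C$.
\end{lemma}
\begin{proof}
Fix $\tilde f$, and let $(O',s')$ be another choice with $O'\subset O$.
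Choose $s''$ by Lemma \ref{lem.eigen} without zeros on the compact set
$s^{-1}(0)-O'$. Indicating the neighborhood by a subscript, we have
\[ \sigma(\tilde f,s)_O=\sigma(\tilde f,s,s'')_O
 =\sigma(\tilde f,s,s'')_{O'}=\sigma(\tilde f,s,s'',s')_{O'}
 =\sigma(\tilde f,s')_{O'}. \]
The second equality is (N1), and the others are Proposition
\ref{prop.deletion}. Two arbitrary choices are compared through the
intersection of their neighborhoods.

Suppose that $f_0$ and $f_1$ are homotopic, and that extensions of both are
given. By the neighborhood extension property, these extensions are
invariantly homotopic over a smaller neighborhood of $F$. So (N2) shows
that $\ell(f)$ depends only on the homotopy class of $f$. A sum of two
classes is represented by placing the maps, and their extensions, on
disjoint half-spaces of $\R^N$. Hence $\ell$ is additive by (N1). A double
suspension replaces $W$ by $\C\times W$, which leaves $\ell$ unchanged by
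Lemma \ref{lem.transverse}.
\end{proof}

\begin{defn}
The \emph{localized equivariant $L$-class}
$\cL_*(g,X;\cS)\in\check H_*(X^g;\C)$ is the linear extension of $\ell$ to
$H^*(X^g;\C)$. We write $L_*(X;\cS)=\cL_*(1,X;\cS)$, and we omit $\cS$ when
it is the complex $\cS_X$ of a generalized Witt space.
\end{defn}

The class $L_*(X;\cS)$ is rational, since for $g=1$ the number $\ell(f)$ is
an integer divided by a power of $\kappa_1$. Let $j:X^g\to X$ denote the
inclusion.

\begin{thm}\label{thm.local}
\begin{enumerate}
\item The class $\cL_*(g,X;\cS)$ depends only on the restriction of $\cS$
and of the action to an arbitrarily small invariant neighborhood of $X^g$.
For generalized Witt spaces, it is preserved by orientation preserving
equivariant homeomorphisms between such neighborhoods.
\item Let $f:S^N\times X\to S^{2r}$ be an invariant map that sends
$\{\infty\}\times X$ to $\infty$ and represents $v\in H^k(X;\C)$, where
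$k=2r-N\equiv n\pmod2$. Then
\[ \langle v,\,j_*\cL_*(g,X;\cS)\rangle=\sigma(g;f^{-1}(\C^r),f). \]
\item $\Sign(g,X;\cS)=\deg\cL_*(g,X;\cS)$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows from Lemma \ref{lem.ell}, together with Lemma
\ref{lem.rigid} in the Witt case. For (2), compute $\ell$ with $O=X$ and
$V=0$. For (3), both sides vanish if $n$ is odd. If $n$ is even, apply (2)
to the projection $S^2\times X\to S^2$, which represents $1$. Lemma
\ref{lem.transverse} then gives
$\sigma(g;\C\times X,\mathrm{pr}_\C)=\Sign(g,X;\cS)$.
\end{proof}

In particular, $h_*\cL_*(g,X)=\cL_*(hgh^{-1},X)$ for every orientation
preserving homeomorphism $h$. We next identify the class in the two
classical situations.

\begin{prop}\label{prop.simplicial}
Let a finite group $G$ act simplicially on a closed oriented triangulated
Witt pseudomanifold $X$, preserving the orientation. Then Banagl's class is
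\[ L_*(g,X)=\frac1{|G|}\sum_{h\in G}h_*j_*\cL_*(g,X). \]
In particular, $\cL_*(1,X)$ is the Goresky-MacPherson-Siegel class.
\end{prop}
\begin{proof}
By \cite[Prop.~9.3]{ban}, $L_*(g,X)$ is the $G$-invariant class with the
following property. If $v$ is represented by a $G$-invariant simplicial map
$f$ from $X$, or from $S^N\times X$ with $N$ large, to a sphere, then
$\langle v,L_*(g,X)\rangle=\Sign(g,f^{-1}(p))$. Here $p$ lies in an open
top dimensional simplex $\Delta^\circ$. It suffices to show that
$j_*\cL_*(g,X)$ takes the same value on $v$, since averaging does not
affect values on invariant classes.

Both values vanish if $f^{-1}(p)$ is odd dimensional. Otherwise, use the
homeomorphism $f^{-1}(\Delta^\circ)\cong\Delta^\circ\times f^{-1}(p)$ of
\cite[Lemma 20.5]{ms}. It is obtained by rescaling barycentric coordinates,
so it carries the action to the product action. After suspending $f$ if
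necessary and moving $p$ to $0$, we are in the situation of Theorem
\ref{thm.local}(2). Near its zero set, $f$ is a projection
$D\times f^{-1}(p)\to D$. By Lemma \ref{lem.rigid}, the intersection
complex there is the pullback of that of the fiber. Now (N1) and Lemma
\ref{lem.transverse} give the value $\Sign(g,f^{-1}(p))$.
\end{proof}

Let $g$ be an orientation preserving diffeomorphism of finite order of an
oriented manifold $M$. We write $\Lambda(g,M)$ for the Poincar\'e dual, in
the Borel-Moore homology of $M^g$, of the Atiyah-Singer class in the
normalization of \cite[p.~12]{zagier}. That class is the product of the
Hirzebruch class of $M^g$ with a characteristic class of the equivariant
normal bundle. It is therefore compatible with restriction to open sets,
and to invariant submanifolds whose normal bundle has an invariant framing.
For closed $M$ and a flat unitary equivariant bundle $E$, the index theorem
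\cite[\S3, \S6]{as} gives
\begin{equation}\label{equ.as}
\Sign(g,M;E)=\langle\tr(g|E),\Lambda(g,M)\rangle,
\end{equation}
where the trace is viewed as a locally constant function on $M^g$.

\begin{prop}\label{prop.smooth}
Suppose that $g$ has finite order, and that some invariant neighborhood $M$
of $X^g$ in the generalized Witt space $X$ is a smooth manifold on which
$g$ acts smoothly. Then $\cL_*(g,X)=\Lambda(g,M)$.
\end{prop}
\begin{proof}
Consider first a cycle $(W,E,(t,s))$ over $V$, where $V^g=0$, the manifold
$W$ and the action are smooth, and $E$ is a flat unitary bundle. Since $s$
vanishes on $W^g$, the function $t$ defines a class $u_t\in H^1_c(W^g)$. We
claim that
\begin{equation}\label{equ.claim}
\nu(W,E,(t,s))=\langle\tr(g|E)\,u_t,\Lambda(g,W)\rangle.
\end{equation}
If $V=0$, we may shrink $W$ and deform $t$ to a smooth invariant function
with regular value $0$, without changing either side. On a collar of
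$t^{-1}(0)$, the claim is (\ref{equ.as}).

For the inductive step, pass to the reduction, whose bundle
$E\otimes\psi^*E_\lambda$ is again unitary. Its fixed set is the disjoint
union of the sets $U^g\cap\{Rt\in I_\pm\}$. On these, the trace of $g$ on
$\psi^*E_\lambda$ is $\tr(g|E_{\lambda,p_\pm})$, and the extension by zero
of $u_{\rho\circ\psi}$ is $\pm u_t$. So reduction multiplies the right side
of (\ref{equ.claim}) by $\kappa_\lambda$. It does the same to the left side
by definition, and the claim follows.

The components of $F=X^g$ have dimension congruent to $n$ modulo $2$, and
the Atiyah-Singer class has even degrees. So we need only evaluate on
classes $v\in H^k(F)$ with $k\equiv n$. Represent $v$ by a map $f$ that is
smooth near $f^{-1}(0)$ and has regular value $0$. Let $O$ be a tubular
neighborhood of $F$, and extend $f$ by the bundle projection. Then
$W_0=\tilde f^{-1}(0)$ is the pullback of the normal bundle of $F$ to the
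closed framed submanifold $f^{-1}(0)\subset\R^N\times F$. Near $W_0$, the
map $\tilde f$ is a projection $D\times W_0\to D$. By Lemma
\ref{lem.transverse} and by (\ref{equ.claim}) for $\R\times W_0$,
\[ \ell(f)=\sigma(g;W_0,s|_{W_0})=\deg\Lambda(g,W_0)
   =\langle v,\Lambda(g,M)\rangle. \qedhere \]
\end{proof}

\section{Application: The $L$-Class of the Orbit Space}\label{sec.main}

We can now prove the averaging formula, without any assumption on the
action.

\begin{thm}\label{thm.main}
Let a finite group $G$ act continuously on a compact space $X$, and let
$\cS$ be a $G$-equivariant duality complex. Then
\[ L_*\big(X/G;(\pi_*\cS)^G\big)
   =\frac1{|G|}\sum_{g\in G}\pi^g_*\,\cL_*(g,X;\cS). \]
If $X$ is an oriented generalized Witt space and $G$ preserves the
orientation, then $X/G$ is an oriented generalized Witt space and
(\ref{equ.main}) holds. If moreover $X/G$ is a topological pseudomanifold,
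then it satisfies the Witt condition.
\end{thm}
\begin{proof}
Put $Y=X/G$. It suffices to evaluate on a class $v\in H^k(Y;\C)$,
$k\equiv n\pmod2$, that is represented by a map $f:S^N\times Y\to S^{2r}$
as in Section \ref{sec.classes}. Apply $r$ reductions to the cycle
$\R\times f^{-1}(\C^r)$. This produces an open set
$W\subset\R\times\R^N\times Y$, a flat bundle $E$ on $W$, and a function
$t$ on $W$ with compact zero set. If $P$ is the nondegenerate quotient of
Novikov's form on $H^m(W;(\pi_*\cS)^G\otimes E)$, where $2m=n+N$, then
\[ \langle v,L_*(Y;(\pi_*\cS)^G)\rangle=\kappa_1^{-r}\sign(P). \]

Let $\widetilde W\subset\R\times\R^N\times X$ be the preimage of $W$. Since
$\pi$ is proper, the preimages of the neighborhoods used in the reductions
are admissible choices upstairs, with the same constants $R$. They are
invariant under all $g\in G$ at once. Let $\widetilde P$ be the
nondegenerate quotient of the form that $t\circ\pi$ defines on
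$H^m(\widetilde W;\cS\otimes\pi^*E)$. By Theorem \ref{thm.local}(2),
\[ \langle v,\pi^g_*\cL_*(g,X;\cS)\rangle
   =\kappa_1^{-r}\Sign(g,\widetilde P)\qquad\text{for all }g\in G. \]

The projection formula identifies $H^m(\widetilde W;\cS\otimes\pi^*E)$ with
$H^m(W;\pi_*\cS\otimes E)$. This respects the forms, because
$u_{t\circ\pi}=\pi^*u_t$. The $G$-invariants form the orthogonal summand
$H^m(W;(\pi_*\cS)^G\otimes E)$. Hence $P=\widetilde P^G$, and the formula
follows from (\ref{equ.character}). The remaining assertions follow from
Theorem \ref{thm.orbit} and Proposition \ref{prop.pseudo}.
\end{proof}

For simplicial actions we recover \cite[Thm.~10.1]{ban}, by Proposition
\ref{prop.simplicial} and the identity $\pi_*h_*=\pi_*$. Since the
homology of the empty set is zero, Theorems \ref{thm.local} and
\ref{thm.main} also extend \cite[Thm.~11.1]{ban}:

\begin{cor}
An orientation preserving periodic homeomorphism of a compact generalized
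Witt space has $\Sign(g,X)=0$ if it has no fixed point. For a free
orientation preserving action of a finite group,
$L_*(X/G)=\frac1{|G|}\pi_*L_*(X)$.
\end{cor}

\section{Actions of Compact Groups}\label{sec.compact}

For compact Lie groups, the equivariant signature remains a local
invariant.

\begin{cor}\label{cor.lie}
Let a compact Lie group act continuously on a compact oriented generalized
Witt space $X$, preserving the orientation. Let $g$ be an element and $A$
the closed subgroup that it generates. Then $\Sign(g,X)$ is determined by
the oriented $A$-space $O$, for any $A$-invariant open neighborhood $O$ of
$X^g$. It vanishes if $X^g=\varnothing$.
\end{cor}
\begin{proof}
A path $\gamma_\tau$ in $A$ defines a homeomorphism
$(\tau,x)\mapsto(\tau,\gamma_\tau x)$ of $\R\times X$. By Lemma
\ref{lem.rigid}, it lifts to the pullback of $\cS_X$, and this lift
restricts to the canonical one on each slice. So $\gamma_\tau$ acts on
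$H^*(X;\cS_X)$ independently of $\tau$. Elements of finite order are dense
in $A$. If such an element $h$ is close enough to $g$, then $X^h\subset O$
and $\Sign(g,X)=\Sign(h,X)=\deg\cL_*(h,X)$. Now apply Theorem
\ref{thm.local}(1).
\end{proof}

We turn to profinite groups. The following is the Hilbert-Smith theorem of
\cite{openai}, which we derive from Corollary \ref{cor.vanish}.

\begin{prop}\label{prop.hs}
A continuous action of a profinite group $G$ on a connected topological
manifold $M$ factors through a finite quotient of $G$.
\end{prop}
\begin{proof}
Passing to $M\times\R$ if necessary, we may assume that $\dim M=2r$. We
first show that every point has a neighborhood on which some open subgroup
acts trivially. Let $B_a$ be the ball of radius $a$ in a chart $\C^r$
centered at the point. Choose an open subgroup $G_0$ whose elements map
$\overline B_5$ into the chart and move each of its points by less than
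$1$. The connected open set $W=G_0B_4\subset B_5$ is invariant. Its
orientation is preserved, since each $\gamma\in G_0$ has degree one on
$B_3$ over $0$. The maps $f:W\to\C^r$ with $|f(y)-y|\le2$ form a convex
set, and their zeros lie in $\overline B_2$. One of them is the
$G_0$-invariant map $f_0(y)=\int_{G_0}\gamma y\,d\gamma$. By (N1), (N2) and
Lemma \ref{lem.transverse},
\[ \sigma(1;W,f_0)=\sigma(1;W,\id)=1. \]

Perform the $r$ reductions with $G_0$-invariant choices. They give an
invariant open set $W'\subset\R\times W$, an invariant function on it with
compact zero set $Z$, and a flat bundle $E$ that is pulled back along an
invariant map $\psi:W'\to(\Sigma_1)^r$. For all $g\in G_0$, we have
$\sigma(g;W,f_0)=\kappa_1^{-r}\Sign(g,P(W'))$.

If $\gamma$ is close to $1$, then the segments from $x\in Z$ to $\gamma x$
lie in $W'$, and $\psi$ maps them to small, hence contractible, loops.
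Parallel transport along these segments therefore agrees with the action of
$\gamma$ on $E$. By homotopy invariance, $\gamma a-a$ restricts to zero on
$Z$ for every $a\in H^r(W';E)$. So an open subgroup $G_1\subset G_0$ acts
trivially on $P(W')$, and
\[ \sigma(g;W,f_0)=1\qquad\text{for all }g\in G_1. \]

Suppose that some $g\in G_1$ moves a point $y_0\in B_1$. Let $\Gamma$ be
the closed subgroup generated by $g$, and put
$f_1(y)=\int_\Gamma\gamma y\,d\gamma-y_0$. This map is $\Gamma$-invariant
and belongs to our convex set, so $\sigma(g;W,f_1)=1$ by (N2). At a fixed
point $y$ of $g$, however, $f_1(y)=y-y_0\ne0$. Corollary \ref{cor.vanish}
gives $\sigma(g;W,f_1)=0$, a contradiction. Thus $G_1$ fixes $B_1$
pointwise.

Let $\Omega\neq\varnothing$ be the interior of $M^{G_1}$, and let
$x\in\overline\Omega$. Then $G_1$ fixes $x$. By the above, $x$ has a
connected $G_1$-invariant open neighborhood on which $G_1$ acts through a
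finite group. By Newman's theorem \cite{newman}, a periodic homeomorphism
of a connected manifold that fixes a nonempty open set pointwise is the
identity. So $x\in\Omega$, and $\Omega=M$. The kernel of the action thus
contains the open subgroup $G_1$.
\end{proof}

\begin{thm}\label{thm.range}
Let $G$ be a compact group.
\begin{enumerate}
\item Suppose that $G$ is totally disconnected and acts continuously on a
compact oriented topological Witt pseudomanifold $X$, preserving the
orientation. Then $X/G$ is an oriented generalized Witt space, and
\[ L_*(X/G)=\int_G\pi^g_*\,\cL_*(g,X)\,dg \]
for the normalized Haar measure.
\item If $G$ is not totally disconnected, then it acts on a closed oriented
manifold, preserving the orientation, so that the orbit space is not a
generalized Witt space.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The points of $X$ that have a Euclidean neighborhood form a dense
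invariant manifold. It has finitely many components, because the top
stratum does. The stabilizer of each component is open. By Proposition
\ref{prop.hs} and density, the action factors through a finite quotient,
and Theorem \ref{thm.main} applies.

(2) By the Peter-Weyl theorem, $G$ maps onto a compact Lie group $H$ of
positive dimension. Choose a circle $S^1\subset H$, and let it act on $S^6$
by suspending the Hopf action on $S^5$. The closed manifold
$H\times_{S^1}S^6$ has an $H$-invariant orientation. Its orbit space is the
suspension of $\mathbb{CP}^2$. This pseudomanifold violates the Witt
condition, since $H_2(\mathbb{CP}^2;\Q)\neq0$. By Proposition
\ref{prop.pseudo}, it is not a generalized Witt space.
\end{proof}

\end{document}
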